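# The limit shape and cutoff for the East model in every dimension and at every density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the shape theorem for the East model on $\mathbb Z^d$, conjectured by Couzinié and Martinelli, for every dimension and density. More generally, for any initial configuration, infection times are given by a deterministic variational formula up to an error $\sqrt n\,\mathrm{polylog}\,n$. This yields cutoff in boxes for every ergodic boundary condition. For the minimal boundary condition we find the exact cutoff window and limit profile. All results also hold for the Modified East model. The main tool is a duality which shows that hitting probabilities are monotone, although the process is not attractive.

## 1. Introduction

### 1.1 The models

Fix $d\ge1$ and $p=1-q\in(0,1)$. The *level* of $x$ is $|x|=x_1+\dots+x_d$, and its *parents* are the sites $x-e_i$. Write $x\preceq y$ for the coordinatewise order, $x\prec y$ if also $x\neq y$, and $[x,y]=\{z\in\mathbb Z^d:x\preceq z\preceq y\}$.

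Each site is infected or healthy. To *resample* a site is to make it infected with probability $q$ and healthy otherwise, using an independent coin. The corresponding product measure is $\pi$.

The dynamics is driven by independent rate-one Poisson clocks. Each clock has a *head* and a set of *tails*.

* In the **East model**, each site is the head of one clock, whose tails are all its parents.
* In the **Modified East model**, each site is the head of $d$ clocks, one for each parent, with that parent as the only tail.

A ring is *legal* if some tail is infected. A legal ring *updates*, that is resamples, the head. Everything below applies to both models.

A *domain* $V$ is a product of finite or infinite integer intervals. The process in $V$ uses only clocks with head in $V$, so the other sites are frozen. We write $\mathbb P_A$ for its law when the initially infected set is $A\subset\mathbb Z^d$. Thus $A\setminus V$ is the boundary condition. For $V=\mathbb Z_+^d$ or $V=\Lambda_L=\{0,\dots,L\}^d$, the *minimal* boundary condition is $A\setminus V=\{-e_1\}$, which leaves only the origin unconstrained.

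Let $\sigma(x)$ be the first update time of $x$. Let $\eta_x\subset[0,\infty)$ be the set of times at which $x$ is infected, and let $\tau(x)=\inf\eta_x$. Put
$$A^+=\{y\in V:\ y\text{ has a parent in }A\}.$$
The constants $C,c>0$ depend only on $d$ and $p$, and may change from line to line.

### 1.2 Previous results

For $d=1$, Blondel [B] proved a law of large numbers for the front. Ganguly, Lubetzky and Martinelli [GLM] proved a central limit theorem and cutoff.

For $d\ge2$, Chleboun, Faggionato and Martinelli [CFM] showed that infection and mixing times are of linear order. Couzinié and Martinelli [CoM, §2] conjectured that front velocities and a limit shape exist. To our knowledge this was open for every $d\geq 2$ and $p\in(0,1)$.

Cutoff for $d\ge2$ was known for the minimal boundary condition, with window $L^{2/3}$, in two regimes. One is small $q$ [CoM]. The other is small $p$, under a condition on oriented percolation thresholds (Campailla and Martinelli [CaM]). Both papers point out that other boundary conditions require the existence of a front velocity.

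More recently, Chleboun [Ch] proved linear pre-cutoff for general oriented kinetically constrained models. The preprint [NE] obtains cutoff and a limit shape for the North-East model, a different model in which an update requires *all* parents to be infected. We use neither result.

### 1.3 New results

**Theorem 1 (infection times from any configuration).** There are constants $C,\beta$ and a continuous, convex, positively homogeneous, permutation-symmetric function $\mu:\mathbb R^d_+\to[0,\infty)$, vanishing only at $0$, with the following property. Put
$$w(n)=\sqrt{n+2}\,\log^\beta(n+2),\qquad m_A(x)=\inf\{\mu(x-y):\ y\in A^+,\ y\preceq x\}.$$
For every domain $V$, every $A$, every $x\in V$ and every $n\ge2$ with $m_A(x)\le n$,
$$\mathbb P_A\big(|\sigma(x)-m_A(x)|>Cw(n)\big)\le Ce^{-\log^2n}.$$
If $x\notin A$, the same holds for $\tau(x)$.

The set $\mathcal S=\{u\in\mathbb R_+^d:\mu(u)\le1\}$ is compact and convex. The next theorem proves both conjectures of [CoM], with a rate.

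**Theorem 2 (limit shape).** Take $V=\mathbb Z^d_+$ with the minimal boundary condition and all sites of $V$ initially healthy.

(a) Almost surely, for all large $t$,
$$(t-Cw(t))\,\mathcal S\cap\mathbb Z^d\ \subset\ \{x\in\mathbb Z^d_+:\tau(x)\le t\}\ \subset\ (t+Cw(t))\,\mathcal S .$$

(b) On the left-hand set, the total variation distance between the law at time $t$ and $\pi$ tends to $0$.

(c) For every $u\in\mathbb R_+^d$, $\mathbb E\,\tau(\lfloor nu\rfloor)/n\to\mu(u)$.

In $\Lambda_L$, a boundary condition is *ergodic* if it contains a parent of the origin. Otherwise the origin is never updated. Let $\mathrm{TV}_A(t)$ be the total variation distance from $\pi$ at time $t$, starting from $A$. Let $t_A=\max_{x\in\Lambda_L}m_A(x)$.

**Theorem 3 (cutoff for all boundary conditions).** As $L\to\infty$, uniformly over all $A$ with ergodic boundary condition,
$$\mathrm{TV}_A(t)\to1\ \text{ for }0\le t\le t_A-Cw(L),\qquad \mathrm{TV}_A(t)\to0\ \text{ for }t\ge t_A+Cw(L).$$
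For any sequence of ergodic boundary conditions $B=B_L$, the chain has worst-case cutoff at the time $t_B\in[cL,CL]$, with window $O(w(L))$. For the fully infected boundary, $t_B=L\min_{\|u\|_\infty=1}\mu(u)+O(1)$.

**Theorem 4 (cutoff profile).** Let $\rho=\mu(e_1)$, the inverse speed of the one-dimensional front. There is $\varsigma=\varsigma(p)>0$ such that, for the minimal boundary condition and every $s\in\mathbb R$,
$$\lim_{L\to\infty}\max_A\mathrm{TV}_A\big(\rho L+s\sqrt L\big)=1-\Phi(s/\varsigma)^d,$$
where $\Phi$ is the standard normal distribution function.

The fluctuations along an axis are of order $\sqrt n$ (Proposition 7.3). So the error in Theorem 1 is optimal up to logarithms.

### 1.4 Method and external inputs

We construct a Markov dual in which an infected head resamples all its tails at once. The duality function is of the type introduced by Sudbury and Lloyd [SL]. A related East–West operator symmetry in one dimension appears in [EJ].

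The duality function is signed, and it is unbounded when $p>q$. We avoid this difficulty by using it only on initially healthy sites and treating all other sites as time-dependent sources. The resulting formula is a probability, and it is monotone in the sources. The true sources depend on the process, but they can be replaced by deterministic ones, one level at a time. This gives approximate subadditivity. Concentration and the rate of convergence then follow by ideas from first-passage percolation due to Kesten [K] and Alexander [A].

We use two published results about the one-dimensional East model.

**(E1) Spectral gap** [AD, CMRT]. There is $\gamma(p)>0$ such that, for all $j$ and all functions $f$ of the sites $1,\dots,j$, with site $0$ infected,
$$\gamma\operatorname{Var}_\pi f\le\sum_{i=1}^j\pi\big(\mathbf 1\{i-1\text{ infected}\}\operatorname{Var}_if\big).$$

**(E2) Central limit theorem** [B; GLM, Theorem 1]. Starting from $\{0\}$, the rightmost infection $R_t$ satisfies $(R_t-vt)/\sqrt t\Rightarrow N(0,\sigma_*^2)$ for some $v>0$ and $\sigma_*\ge0$. This is needed only for Theorem 4.

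## 2. Duality

Fix a target site $b$ and a finite set $W\subset\{y:y\prec b\}$. Keep only the clocks with head in $W\cup\{b\}$.

A *source* is a family $\omega=(\omega_y)_{y\in\mathbb Z^d}$ of Borel subsets of $[0,\infty)$. Unions and inclusions of sources are taken site by site. A ring at time $s$ is *forced* if $s\in\omega_y$ for one of its tails $y$. In the **$(W,\omega)$-process** all sites start healthy, and a ring updates its head if it is forced or has an infected tail in $W$.

In the **$W$-dual**, $b$ is permanently infected and all other sites start healthy. When a clock with an infected head rings, all its tails are *visited*, and those in $W$ are resampled independently. Let $J_y$ be the set of visit times of $y$, and let $\sigma^*(y)=\inf J_y$. The dual has law $\mathbb P^*$ and is always taken independent of the forward process. Define
$$F_t(\omega)=\mathbb P^*\big(t\notin\omega_y+J_y\text{ for all }y\big),$$
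where $+$ denotes the sumset. **The function $F_t$ is decreasing in $\omega$**, and it depends only on $(\omega_y)_{y\prec b}$.

**Proposition 2.1.** In the $(W,\omega)$-process, the probability that $b$ is not updated during $[0,t]$ is $F_t(\omega)$.

*Proof.* Condition on the rings in $[0,t]$ and number them $1,\dots,n$ chronologically. For $X,Y\subset W$, let $\alpha_i(X)$ be the indicator that ring $i$ is forced or has a tail in $X$. Let $\alpha_i^*(Y)$ be the indicator that its head lies in $Y\cup\{b\}$. Define substochastic matrices on the subsets of $W$:

* $P_i$ does nothing if $\alpha_i(X)=0$. Otherwise it kills the chain if the head is $b$, and resamples the head if not.
* $Q_i$ does nothing if $\alpha^*_i(Y)=0$. Otherwise it kills the chain if the ring is forced, and resamples the tails in $W$ if not.

Let $\Theta(X,Y)=(-p/q)^{|X\cap Y|}$. Since $p+q(-p/q)=0$, resampling a set $S$ in the first argument turns $\Theta(X,Y)$, on average, into $\Theta(X,Y)\mathbf 1\{S\cap Y=\emptyset\}$. The same holds with the arguments exchanged. Hence
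$$(P_i\Theta)(X,Y)=\Theta(X,Y)\big(1-\alpha_i(X)\alpha_i^*(Y)\big)=(\Theta Q_i^{\mathsf T})(X,Y).$$
It follows that $P_1\cdots P_n\Theta=\Theta(Q_n\cdots Q_1)^{\mathsf T}$. Since $\Theta(\cdot,\emptyset)=\Theta(\emptyset,\cdot)=1$, the $(\emptyset,\emptyset)$ entry gives
$$(P_1\cdots P_n\mathbf 1)(\emptyset)=(Q_n\cdots Q_1\mathbf 1)(\emptyset).$$
The left side is the conditional probability that $b$ is not updated. The right side is the probability that the dual, driven by the rings reflected by $s\mapsto t-s$, visits no $y$ at a time in $t-\omega_y$. Reflection preserves the law of the clocks, so averaging completes the proof. ∎

For $x\in\mathbb Z_+^d\setminus\{0\}$, let $T(x)$ denote $\sigma(x)$ when $V=\mathbb Z^d$ and $A=\{0\}$. Put $T(0)=0$. In this process the origin stays infected, and infection never leaves $\mathbb Z_+^d$. Updating $x$ requires successive rings along one of at most $d^{|x|}$ oriented paths, so
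$$\mathbb P(T(x)\le t)\le (dt)^{|x|}/|x|!\,.\tag{2.1}$$

The *free dual* from $b$ is the dual in which all clocks are kept and every visited site is resampled. Its visits to $a\prec b$ are those of the $W$-dual with $W=[a,b]\setminus\{a,b\}$. Apply Proposition 2.1 with $\omega_a=[0,\infty)$ and all other $\omega_y$ empty. This gives, for the free dual,
$$\sigma^*(a)\overset{\rm law}=T(b-a).\tag{2.2}$$

We next apply the duality to the true process in $V$, whose trajectory $\eta=(\eta_y)$ is a random source. Let $\mathcal F_k$ be generated by the clocks with head at level at most $k$ and by the coins at those levels. For a source $\omega$, write $\omega^k$, $\omega^{>k}$, $\omega^{\ge k}$ and $\omega|_W$ for its restrictions to the indicated levels or sites. These are empty elsewhere.

**Lemma 2.2.** Let $b\in V$ and $W\subset V\setminus A$, and let $\omega$ be deterministic. Set $M_k=F_t(\eta^k\cup\omega^{>k})$. Then
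$$M_{|b|-1}=\mathbb P_A(\sigma(b)>t\mid\mathcal F_{|b|-1}),$$
and, for $k<|b|$,
$$M_{k-1}=\mathbb E_A\big[F_t(\eta^k|_W\cup\omega^{\ge k})\mid\mathcal F_{k-1}\big].$$

*Proof.* The first identity is immediate from Proposition 2.1.

For the second, fix $\eta^{k-1}$ and consider the $(W,\eta^{k-1}\cup\omega^{\ge k})$-process. Its sites below level $k$ stay healthy. Because $W\subset V\setminus A$, its trajectory $\xi$ at level $k$ has the conditional law of $\eta^k|_W$ given $\mathcal F_{k-1}$. Given $\xi$, the higher levels evolve as in the $(W,\xi\cup\omega^{\ge k})$-process. Apply Proposition 2.1 to both processes. ∎

Suppose that $A=\{0\}$ and $V=\mathbb Z^d$, or that we start all healthy with the minimal boundary condition. Taking $W=[0,b]\setminus\{0,b\}$ and $\omega=\emptyset$ makes $(M_k)$ a martingale. So in these two cases
$$\mathbb P_A(\sigma(b)>t\mid\mathcal F_k)=F_t(\eta^k),\qquad0\le k<|b|.\tag{2.3}$$

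## 3. Local recurrence

Write $\varepsilon(K)$ for any function of the form $C\exp(-K^c)$.

We need estimates for both the forward process and the duals. In the forward process, call the tails of a clock its *inputs* and the head its *output*, and regard an update as a visit. In a dual, exchange inputs and outputs, reverse the order of the levels, and regard the sites outside $W$ as frozen.

In both cases inputs lie one level below outputs. A ring with an infected input visits the outputs and resamples those that are not frozen. Lemmas 3.1, 3.2 and 3.3(a) hold for either process, from any initial state.

**Lemma 3.1.** For each finite set $D$ and time $t$, there is a coupling with a configuration $\xi\sim\pi$ on $D$ such that the process at time $t$ agrees with $\xi$ at every site of $D$ resampled by time $t$.

*Proof.* Give each site its own sequence of coins and one spare coin. Let $\xi_y$ be the last coin used at $y$ by time $t$, or the spare coin if none was used. The number of coins used at $y$ is determined by the clocks and by the coins at lower levels. Revealing the sites in order of increasing level shows that $\xi\sim\pi$. ∎

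Write $y\to z$ if $y$ is an input and $z$ a non-frozen output of the same clock. Let $D_\ell(z)$ consist of $z$ and the sites from which $z$ can be reached by fewer than $\ell$ arrows. It has at most $\ell^d$ sites. The next lemma adapts arguments of [AD] and [CFM].

**Lemma 3.2.** Suppose $z$ is infected at time $0$. For all $s,R\ge0$ and $\ell\geq1$:

(a) $\mathbb P(D_\ell(z)\text{ has no infection at time }s)\le p^\ell$;

(b) $\mathbb E\exp\big(-\mathrm{Leb}(\eta_z\cap[s,s+R])\big)\le\varepsilon(R)$.

*Proof.* (a) Suppose $D=D_\ell(z)$ is healthy at time $s$. Then $z$ has been resampled, so some $z_1\to z$ was infected earlier. If $\ell>1$, then $z_1$ is healthy at time $s$, so it too has been resampled. Continuing in this way, at least $\ell$ sites of $D$ have been resampled. In the revealing procedure of Lemma 3.1, the first $\ell$ resampled sites must all be found healthy. This has probability at most $p^\ell$.

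(b) Put $R'=R/(2\ell^d)$. By (a) and Markov's inequality, with probability at least $1-2p^\ell$ the set $D$ contains an infection during at least half of $[s,s+R]$. In that case one of the events
$$E_y=\{\mathrm{Leb}(\eta_y\cap[s,s+R])\ge R'\},\qquad y\in D,$$
occurs. The event $E_z$ contributes at most $e^{-R'}$ to the expectation.

Fix $y\in D\setminus\{z\}$ and condition on the trajectories at the level of $y$ and below. Let $D'$ be the set of non-frozen sites of $D$ above that level. All inputs of clocks with an output in $D'$ lie in $D$. So $D'$ evolves as a Markov chain with a piecewise constant generator $\mathcal G_u$, which is self-adjoint in $L^2(\pi)$ at each time $u$.

Choose a path $y\to y_1\to\dots\to y_j=z$ and let $\Gamma=\{y_1,\dots,y_j\}$. Suppose $u\in\eta_y$. In the Dirichlet form keep only the clocks along this path. The variance in a block of sites dominates the averaged variance in any one of them, so (E1) gives
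$$-\pi(f\mathcal G_uf)\ge\gamma\,\pi(\operatorname{Var}_\Gamma f).$$
Let $\chi$ be the indicator that $z$ is infected, and let $\bar f$ be the average of $f$ over $\Gamma$. Then
$$q\,\pi(\bar f^2)=\pi(\chi\bar f^2)\le2\pi(\chi f^2)+2\pi(\operatorname{Var}_\Gamma f),\qquad \pi(f^2)=\pi(\bar f^2)+\pi(\operatorname{Var}_\Gamma f).$$
Thus $\mathcal G_u-\chi\le-c$ as an operator when $u\in\eta_y$. At all other times $\mathcal G_u-\chi\le0$.

By the Feynman–Kac formula, on $E_y$ and for any state of $D'$ at time $s$, the conditional expectation in (b) is at most $\min(p,q)^{-\ell^d/2}e^{-cR'}$. Altogether, the expectation is at most
$$2p^\ell+\ell^dC^{\ell^d}e^{-cR/\ell^d}.$$
Take $\ell=\lceil R^{1/(2d+1)}\rceil$. ∎

**Lemma 3.3.**

(a) If a clock with output $y$ has an infected input at time $0$, then for all $s,R\geq 0$,
$$\mathbb P(y\text{ is not visited in }(s,s+R))\le\varepsilon(R).$$

(b) If $y\in A^+$, then $\mathbb P_A(\sigma(y)\vee\tau(y)>K)\le\varepsilon(K)$. Moreover, for $x\in V$ with $x\succeq y$,
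$$\|\sigma(x)\vee\tau(x)\|_2\le C(|x-y|+1).$$

(c) Let $y\in A$, and let $u$ be any random time determined by an independent dual. Then
$$\mathbb P_A\otimes\mathbb P^*\big(\sigma^*(y)+K\le u<\infty,\ \ u\notin\eta_y+J_y\big)\le\varepsilon(K).$$

*Proof.* (a) The clock is independent of the trajectory of its input. Apply Lemma 3.2(b).

(b) Let $R=\lfloor\sqrt K\rfloor$. By (a), $y$ is updated at least $R$ times before time $K$, except with probability $R\varepsilon(R)$. Its first $R$ coins are all healthy with probability $p^R$. This proves the first bound. For the second, apply the strong Markov property successively along an oriented path from $y$ to $x$.

(c) Let $R=\lfloor\sqrt{K/2}\rfloor$. Apply (a) to the dual restarted at $\sigma^*(y)$. Except with probability $R\varepsilon(R)$, the set $J_y$ meets each interval $\sigma^*(y)+(2iR,(2i+1)R)$, $0\le i<R$. If also $u\ge\sigma^*(y)+K$, then $u-J_y$ contains points $0\le s_1<\dots<s_R$ with gaps at least $R$.

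Condition on the dual. By Lemma 3.2(b), $\eta_y$ meets each interval $(s_i,s_{i+1})$, except with probability $R\varepsilon(R)$. Suppose it does, and that $y$ is healthy at every $s_i$. Then each $(s_i,s_{i+1}]$ contains an update of $y$, and the last such update is healthy. The update times of $y$ are independent of its coins, so this has probability at most $p^{R-1}$. ∎

## 4. Comparison with a single infection

The next proposition replaces attractiveness. Infections cannot cooperate to beat a union bound, and extra infections can cause only a short delay.

**Proposition 4.1.** Let $V$ be a domain, $b\in V$, $A\subset\mathbb Z^d$ and $t,K\ge0$.

(a) $\displaystyle\mathbb P_A(\sigma(b)\le t)\le\sum_{y\in A^+,\,y\preceq b}\mathbb P(T(b-y)\le t)$.

(b) If $a\in A\cap V$ and $a\prec b$, then
$$\mathbb P_A(\sigma(b)>t+K\mid\mathcal F_{|a|})\le\mathbb P(T(b-a)>t)+\mathcal E,$$
where $\mathcal E\ge0$ and $\mathbb E_A\mathcal E\le(|b-a|+1)^d\varepsilon(K)$.

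*Proof.* (a) We may assume $b\notin A^+$, since $T(0)=0$. Fix $N\geq1$ and put $k_0=|b|-N$. Define
$$Y=\{y\prec b:\ y\in A\cup A^+\text{ or }|y|=k_0\},\qquad W=\{y\in V\setminus Y:\ y\prec b,\ |y|>k_0\}.$$
Let $\omega_y=[0,\infty)$ for $y\in Y$, and let $\omega_y=\emptyset$ otherwise.

A site $y\prec b$ of level at least $k_0$ that is not in $W\cup Y$ is frozen and healthy. Hence $\eta^k\subset\eta^k|_W\cup\omega^k$ on $\{y\prec b\}$ for all $k\ge k_0$. By Lemma 2.2 and the monotonicity of $F_t$, the sequence $(M_k)_{k_0\le k<|b|}$ is a submartingale with $M_{k_0}\ge F_t(\omega)$. Therefore
$$\mathbb P_A(\sigma(b)\le t)\le1-F_t(\omega)=\mathbb P^*(\text{the $W$-dual visits $Y$ by time }t).$$

The $W$-dual never visits $A$, because $W\cup\{b\}\subset V\setminus A^+$. Until its first visit to $Y$, it agrees on $V$ with the free dual, because $[y,b]\subset V$ for every $y\in V$. So that first visit is also a visit of the free dual. By (2.2) and (2.1), the last probability is at most the sum in (a) plus $(N+1)^d(dt)^N/N!$. Let $N\to\infty$.

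(b) Now define
$$Y=(A\cap[a,b])\setminus\{b\},\qquad W=[a,b]\setminus(Y\cup\{b\}).$$
Let $\omega_y=[K,\infty)$ for $y\in Y$, and let $\omega_y=\emptyset$ otherwise. Use the time horizon $t+K$ in Lemma 2.2. For $y\in Y$, define the following function of $\eta_y$:
$$\mathcal E_y=\mathbb P^*\big(\sigma^*(y)\le t,\ t+K\notin\eta_y+J_y\big).$$
Lemma 3.3(c) gives $\mathbb E_A\mathcal E_y\le\varepsilon(K)$.

For $y\in Y$, we have $t+K\in\omega_y+J_y$ exactly when $\sigma^*(y)\le t$. So the definition of $F_{t+K}$ gives, for $|a|\le k<|b|$,
$$M_k=F_{t+K}(\eta^k\cup\omega^{>k})\le F_{t+K}(\eta^k|_W\cup\omega^{\ge k})+\sum_{y\in Y,\ |y|=k}\mathcal E_y .$$
For $k>|a|$, the first term on the right has conditional mean $M_{k-1}$ given $\mathcal F_{k-1}$. For $k=|a|$ it equals $F_{t+K}(\omega)$. Summing over the levels,
$$\mathbb P_A(\sigma(b)>t+K\mid\mathcal F_{|a|})\le F_{t+K}(\omega)+\sum_{y\in Y}\mathbb E_A[\mathcal E_y\mid\mathcal F_{|a|}].$$

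Finally, $F_{t+K}(\omega)$ is the probability that the $W$-dual has not visited $Y$ by time $t$. On that event it agrees with the free dual on $[a,b]$ up to time $t$, and the free dual has not visited $a$. By (2.2), $F_{t+K}(\omega)\le\mathbb P(T(b-a)>t)$. ∎

## 5. Concentration and the time constant

In this section $V=\mathbb Z^d$ and $A=\{0\}$. Put $g(x)=\mathbb E\,T(x)$. By (2.1) and Lemma 3.3(b), $c|x|\le g(x)\le C|x|$.

**Proposition 5.1.** Let $b\in\mathbb Z^d_+\setminus\{0\}$, and let $N$ be the largest number of sites of $[0,b]$ on one level. For all $r\ge2$,
$$\|T(b)-g(b)\|_r\le Cr^CN^{1/r}\sqrt{|b|}.$$

*Proof.* Let $X_k=\mathbb E[T(b)\mid\mathcal F_k]$, so that $X_0=g(b)$ and $X_{|b|}=T(b)$. For $1\le k<|b|$, let $H_k=\{y\in[0,b]:|y|=k\}$. Integrating (2.3) over $t$ gives, in terms of the free dual from $b$,
$$X_k=\mathbb E^*\,\mathrm{Leb}\Big([0,\infty)\setminus\bigcup_{y\in H_k}(\eta_y+J_y)\Big).$$
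The set $\eta_y+J_y$ has infimum $\tau(y)+\sigma^*(y)$. Put
$$\Delta_y=\mathrm{Leb}\{s\ge0:\ \tau(y)+\sigma^*(y)+s\notin\eta_y+J_y\}.$$
Then
$$0\le X_k-\mathbb E^*\min_{y\in H_k}\big(\tau(y)+\sigma^*(y)\big)\le\mathbb E^*\max_{y\in H_k}\Delta_y.\tag{5.1}$$

Restart the forward process at $\tau(y)$ and apply Lemma 3.3(c) with $u=\sigma^*(y)+s$. Minkowski's inequality gives, under $\mathbb P\otimes\mathbb P^*$,
$$\|\Delta_y\|_r\le\int_0^\infty\varepsilon(s)^{1/r}\,ds\le Cr^C.$$

Let $\phi(y)$ be the first time a parent of $y$ is infected. It is $\mathcal F_{k-1}$-measurable, and $\|\tau(y)-\phi(y)\|_r\le Cr^C$ by Lemma 3.3(b). The variable
$$Z=\mathbb E^*\min_{y\in H_k}(\phi(y)+\sigma^*(y))$$
is also $\mathcal F_{k-1}$-measurable. By (5.1),
$$\|X_k-X_{k-1}\|_r\le2\|X_k-Z\|_r\le2\Big\|\max_{y\in H_k}\big(\Delta_y+\tau(y)-\phi(y)\big)\Big\|_r\le Cr^CN^{1/r}.$$
The same final bound holds for $k=|b|$, by taking $Z=\phi(b)$. Conclude with Burkholder's inequality,
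$$\|X_{|b|}-X_0\|_r\le r\Big(\sum_k\|X_k-X_{k-1}\|_r^2\Big)^{1/2}.\qquad∎$$

Let $r_n=2+2\log^2n$, and note that $(n+1)^{d/r_n}\le C$. We can therefore fix $\beta$ so that
$$\|T(b)-g(b)\|_{r_n}\le Cw(n)\qquad\text{whenever }|b|\le n.\tag{5.2}$$
In particular, the maximum of at most $(n+1)^d$ variables, each distributed as some $|T(b)-g(b)|$ with $|b|\le n$, has mean at most $Cw(n)$.

**Lemma 5.2.**

(a) For $x,y\in\mathbb Z_+^d$, $\ g(x+y)\le g(x)+g(y)+Cw(|y|)$.

(b) For $b\in\mathbb Z^d_+$ and $0\le k\le|b|$, there is $y\in[0,b]$ with $|y|=k$ and
$$g(y)+g(b-y)\le g(b)+Cw(|b|).$$

*Proof.* (a) Assume $x,y\neq0$ and put $n=|y|$. For any initial set $A'\ni x$, Proposition 4.1(b) with $K=\sqrt n+t/n$ gives
$$\mathbb P_{A'}\big(\sigma(x+y)>\sqrt n+(1+1/n)t\big)\le\mathbb P(T(y)>t)+(n+1)^d\varepsilon(\sqrt n+t/n).$$
Integrating over $t$ yields $\mathbb E_{A'}\sigma(x+y)\le g(y)+C\sqrt n$. Also $\mathbb E\tau(x)\le g(x)+C$, by Lemma 3.3(b) applied at time $T(x)$. Now use the strong Markov property at $\tau(x)$.

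(b) We may assume $0<k<|b|$. By (5.1) and $\tau(y)\ge T(y)$,
$$g(b)\ge\mathbb E\,\mathbb E^*\min_{y\in H_k}\big(T(y)+\sigma^*(y)\big).$$
By (2.2) and the remark after (5.2), the right side is at least $\min_{y\in H_k}(g(y)+g(b-y))-Cw(|b|)$. ∎

**Proposition 5.3.** There is a continuous, convex, positively homogeneous, symmetric function $\mu$ on $\mathbb R_+^d$ such that $c|u|\le\mu(u)\le C|u|$ and
$$|g(x)-\mu(x)|\le Cw(|x|)\qquad\text{for all }x\in\mathbb Z^d_+.$$

*Proof.* For $\ell$ a power of two and $u\in\mathbb R^d_+$, define
$$\mu_\ell(u)=\min\Big\{\sum_y\alpha_yg(y):\ \alpha_y\ge0,\ \sum_y\alpha_yy=u\Big\},$$
where $y$ ranges over the sites of $\mathbb Z_+^d$ with $|y|=\ell$. Every such representation has $\sum\alpha_y=|u|/\ell$. The function $\mu_\ell$ is convex, homogeneous and symmetric, and it lies between $c|u|$ and $C|u|$. Its epigraph is a finitely generated cone, so it is continuous on the closed orthant.

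Apply Lemma 5.2(a) to $y+y$, and use Lemma 5.2(b) to halve vectors of level $2\ell$. This gives
$$|\mu_{2\ell}(u)-\mu_\ell(u)|\le C|u|\,w(\ell)/\ell.$$
Hence $\mu_\ell$ converges locally uniformly to a function $\mu$ with the stated properties, and
$$|\mu_\ell(u)-\mu(u)|\le C|u|\,w(\ell)/\ell.\tag{5.3}$$
It remains to bound $\psi=g-\mu$. Let $n=|x|\ge1$.

*Lower bound.* Let $\ell$ be the largest power of two not exceeding $n$. Split $x=y+x'$ as in Lemma 5.2(b), with $|y|=\ell$. By (5.3), $g(y)\ge\mu_\ell(y)\ge\mu(y)-Cw(n)$. Since $\mu$ is subadditive, $\psi(x)\ge\psi(x')-Cw(n)$, and $|x'|\le n/2$. Iterating gives $\psi(x)\ge-Cw(n)$.

*Upper bound.* For $n\ge2d$, choose a power of two $\ell\in(n/4d,n/2d]$. The linear program defining $\mu_\ell(x)$ has an optimal solution with at most $d$ nonzero coefficients $\alpha_y$. Put
$$x'=x-\sum_y\lfloor\alpha_y\rfloor y=\sum_y(\alpha_y-\lfloor\alpha_y\rfloor)y .$$
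Then $x'\in\mathbb Z_+^d$ and $|x'|\le d\ell\le n/2$. At most $4d$ applications of Lemma 5.2(a) give
$$g(x)\le g(x')+\sum_y\lfloor\alpha_y\rfloor g(y)+Cw(n)\le g(x')+\mu_\ell(x)-\mu_\ell(x')+Cw(n).$$
By (5.3), $\psi(x)\le\psi(x')+Cw(n)$. Iterate until the level is less than $2d$. ∎

Combining this with (5.2) and Markov's inequality, we obtain
$$\mathbb P\big(|T(b)-\mu(b)|\ge Cw(n)\big)\le e^{-2\log^2n}\qquad\text{whenever }|b|\le n.\tag{5.4}$$

## 6. Proofs of Theorems 1–3

**Proof of Theorem 1.** Choose $y\in A^+$ attaining $m_A(x)$. Then $|x-y|\le Cn$.

*Upper bound.* If $y=x$, use Lemma 3.3(b). Otherwise, that lemma gives $\tau(y)\le\sqrt n$ except with probability $\varepsilon(\sqrt n)$. Restart at $\tau(y)$, and apply Proposition 4.1(b) with $a=y$ and $K=\sqrt n$, followed by (5.4). This gives $\sigma(x)\le m_A(x)+Cw(n)$ with the required probability.

*Lower bound.* Let $t=m_A(x)-Cw(n)\le n$. We may assume $t\geq0$. Apply Proposition 4.1(a) with $b=x$. The sum has at most $Cn^d$ terms with $|x-y|\le e^2dn$. By (5.4), each of them is at most $e^{-2\log^2n}$ if $C$ is large. By (2.1), the other terms sum to at most
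$$\sum_{j>e^2dn}(j+1)^d(dn)^j/j!\le Ce^{-n}.$$

Finally, if $x\notin A$ then $\tau(x)\ge\sigma(x)$. Lemma 3.3(b), applied at time $\sigma(x)$, gives $\mathbb P_A(\tau(x)-\sigma(x)>\sqrt n)\le\varepsilon(\sqrt n)$. ∎

**Proof of Theorem 2.** Here $A^+=\{0\}$, so $m_A=\mu$. By Theorem 1 and Borel–Cantelli, almost surely $|\tau(x)-\mu(x)|\le Cw(\mu(x))$ for all but finitely many $x$. All $\tau(x)$ are finite, so (a) follows.

By a union bound, all sites of the left-hand set have been updated by time $t$ with probability tending to one. Lemma 3.1 then gives (b).

Theorem 1 and the continuity of $\mu$ give $\tau(\lfloor nu\rfloor)/n\to\mu(u)$ in probability. These variables are bounded in $L^2$ by Lemma 3.3(b), which proves (c). ∎

**Proof of Theorem 3.** Since $0\in A^+$, we have $t_A\le CL$. By Theorem 1 and a union bound, all sites are updated by time $t_A+Cw(L)$ with probability $1-o(1)$. Lemma 3.1 gives the upper bound on $\mathrm{TV}_A$.

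For the lower bound, let $x$ attain $t_A$. For a configuration $\xi$ in $\Lambda_L$, let $f(\xi)$ be the probability that $x$ is updated within time $\sqrt L$, starting from $\xi$ with the given boundary condition. If $t\le t_A-Cw(L)$ with $C$ large, the mean of $f$ at time $t$ is at most $\mathbb P_A(\sigma(x)\le t+\sqrt L)=o(1)$.

We claim that $\pi(f)=1-o(1)$, which implies $\mathrm{TV}_A(t)\to1$. Let $j=\lfloor L^{1/4}\rfloor$. With $\pi$-probability at least $1-p^j$, some $y\in[0,x]$ with $|x-y|\le j$ has an infected parent. Indeed, if $|x|\le j$ take $y=0$, and otherwise inspect a path of $j$ sites below $x$. Given such a $y$, Lemma 3.3(b) gives $1-f\le Cj/\sqrt L$. This proves the claim.

If $A$ has boundary condition $B$, then $A^+\supset B^+$ and so $t_A\le t_B$. Equality holds for the all-healthy start $A=B$. Every site of $B^+$ has a zero coordinate, so $t_B\ge m_B((L,\dots,L))\ge cL$.

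For the fully infected boundary, $B^+$ consists of all sites with a zero coordinate. Put $\rho_*=\min_{\|u\|_\infty=1}\mu(u)$. The corner $(L,\dots,L)$ gives $t_B\ge\rho_*L$. Conversely, given $x$, let $x_i$ be its smallest coordinate. By symmetry there is a minimizer $u$ with $u_i=1$. Then $x-\lceil x_iu\rceil\in B^+$, and $\mu(\lceil x_iu\rceil)\le\rho_*L+C$ by subadditivity. ∎

## 7. The cutoff profile

The key step in [CoM] and [CaM] is to show that the far corner of the box is reached before the ends of the axes. We now prove this at every density.

Consider the one-dimensional model with clocks of any fixed rate and with target site $n$. Let $1\le k\le n$, and let $I\subset[0,\infty)$ be nonempty and locally finite. Define $h_k(I)$ as the expected first update time of $n$ when the sites $k,\dots,n$ start healthy and site $k$ is updated exactly at the times in $I$.

**Lemma 7.1.** If $I'\subset I$, then $h_k(I')\ge h_k(I)+q(\min I'-\min I)$.

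*Proof.* For $k=n$ this is clear, since $h_n(I)=\min I$. Let $k<n$. The points of $I$ cut $[\min I,\infty)$ into half-open intervals. Let $N(I,O)$ be the number of these intervals that meet a set $O$. Site $k$ is healthy at all times in $O\cap[0,\infty)$ with probability $p^{N(I,O)}$. Proposition 2.1 therefore gives
$$h_k(I)=\mathbb E^*\int_0^\infty p^{N(I,\,t-J_k)}\,dt .$$
We always have $N(I',O)\le N(I,O)$. When $t-\min J_k\in(\min I,\min I')$, we have $N(I',t-J_k)=0$ and $N(I,t-J_k)\ge1$. For these $t$ the two integrands differ by at least $q$. ∎

**Proposition 7.2.** For every $p\in(0,1)$ and $2\le j\le d$, $\ \mu(e_1+\dots+e_j)<\rho$.

*Proof.* On a coordinate face, the process started from $\{0\}$ is the lower-dimensional process. So we may assume $j=d$. Define $h_k$ using one-dimensional clocks of rate $d$.

In the $d$-dimensional process started from $\{0\}$, let $U_k$ be the set of all update times at level $k$. For $s\geq\min U_k$, let $y_k(s)$ be the most recently updated site of level $k$. Let $\xi_k$ be the set of times $s$ at which $y_k(s)$ is infected. Distinct updates use independent coins. So, given $U_k$, the set $\xi_k$ is distributed as the trajectory of a single site updated at the times $U_k$.

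Call a ring at time $s$ *selected* if $s\in\xi_k$ and its clock is one of the $d$ clocks having $y_k(s)$ as a tail. Let $U'_{k+1}$ be the set of times of selected rings. These rings are legal, so $U'_{k+1}\subset U_{k+1}$. Given $\mathcal F_k$, the set $U'_{k+1}$ is a Poisson process of rate $d$ on $\xi_k$, exactly as in the one-dimensional model. Hence Lemma 7.1 gives, for $1\le k<n$,
$$\mathbb E h_k(U_k)=\mathbb Eh_{k+1}(U'_{k+1})\ge\mathbb Eh_{k+1}(U_{k+1})+q\,\mathbb E[\min U'_{k+1}-\min U_{k+1}].\tag{7.1}$$

We claim that the last expectation is at least $c$. Let $\theta$ be the first time that level $k-1$ contains an infection, say at $y$. No ring is selected before $\theta$. Let $G\in\mathcal F_k$ be the event that $y+e_1$ and $y+e_2$ are both infected throughout $[\theta+1,\theta+2]$. The strong Markov property gives $\mathbb P(G)\ge c$, since it suffices to prescribe the rings and coins at these three sites for two units of time.

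On $G$, at least $2d-1\ge d+1$ clocks with head at level $k+1$ have an infected tail throughout $[\theta+1,\theta+2]$. At most $d$ clocks are selected at any time. Given $\mathcal F_k$, the selected rings and the other legal rings form independent Poisson processes. So on $G$, with conditional probability at least $e^{-3d}(1-e^{-1})$, we have $\min U_{k+1}\le\theta+2$ and $\min U'_{k+1}\ge\theta+3$. This proves the claim.

The set $U_1$ is a Poisson process of rate $d$, so $\mathbb Eh_1(U_1)=g(ne_1)/d$. Summing (7.1) gives
$$\frac{g(ne_1)}d\ \ge\ \mathbb E\min_{x\in\mathbb Z^d_+,\,|x|=n}T(x)+c(n-1)\ \ge\ \frac nd\,\mu(1,\dots,1)-Cw(n)+c(n-1).$$
The last step uses (5.2), Proposition 5.3, and the convexity and symmetry of $\mu$. Divide by $n$ and let $n\to\infty$. ∎

For $d\geq 2$ and $u_1\ge\dots\ge u_d\ge u_{d+1}=0$, write $u=\sum_j(u_j-u_{j+1})(e_1+\dots+e_j)$. Subadditivity and Proposition 7.2 give
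$$\mu(u)\le\rho u_1-cu_2.\tag{7.2}$$

Write $T_n=T(ne_1)$. The variance in (E2) is allowed to vanish, so we must also rule that out.

**Proposition 7.3.** $(T_n-\rho n)/\sqrt n\Rightarrow N(0,\varsigma^2)$ for some $\varsigma>0$.

*Proof.* Work in dimension one. Lemma 3.2(a), applied to site $n-1$ at time $T_n$, gives
$$\mathbb P(R_t\ge n)\le\mathbb P(T_n\le t)\le\mathbb P(R_t\ge n-\ell)+p^\ell.$$
Take $\ell=\lfloor n^{1/4}\rfloor$. Then (E2) yields the convergence, with $\rho=1/v$ and $\varsigma^2=\sigma_*^2/v^3$.

Proposition 5.1 with $N=1$ shows that $(T_n-\mathbb ET_n)/\sqrt n$ is bounded in $L^4$. So $\varsigma=0$ would imply $\operatorname{Var}T_n=o(n)$. It therefore suffices to prove $\operatorname{Var}T_n\ge cn$.

Define $h_k$ using rate-one clocks. Then $\mathbb E[T_n\mid\mathcal F_{k-1},U_k]=h_k(U_k)$. By orthogonality of martingale increments,
$$\operatorname{Var}T_n\ge\sum_{k=1}^n\mathbb E\operatorname{Var}\big(h_k(U_k)\mid\mathcal F_{k-1}\big).$$
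Given $\mathcal F_{k-1}$, the set $U_k$ is a Poisson process on $\eta_{k-1}$, which has infinite measure by Lemma 3.2(b). Let $B_1$ and $B_2$ be the first and second portions of $\eta_{k-1}$ of measure one.

Passing from the conditioning $U_k\cap B_1=\emptyset$ to the conditioning $U_k\cap B_1\neq\emptyset$ amounts to adding points in $B_1$. By Lemma 7.1 this never increases $h_k$, and it decreases $h_k$ by at least $q$ when $U_k\cap B_2=\emptyset$. The two conditional means thus differ by at least $q/e$. So each summand is at least $e^{-1}(1-e^{-1})(q/e)^2$. ∎

**Proof of Theorem 4.** Let $t=\rho L+s\sqrt L$. Given $\mathcal F_0$, which is generated by the clocks and coins of the origin, the $d$ coordinate axes evolve independently. For an integer $\ell<L$, put $z_i=(L-\ell)e_i$.

*Lower bound.* Take $\ell=\lfloor L^{1/4}\rfloor$ and start with all of $\Lambda_L$ healthy. Consider the event that each segment $[z_i,Le_i]$ contains an infection. Its $\pi$-probability tends to one. At time $t$ it requires $\sigma(z_i)\le t$ for every $i$. By (2.3) and the monotonicity of $F_t$,
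$$\mathbb P_A(\sigma(z_i)\le t\mid\mathcal F_0)\le\mathbb P(T_{L-\ell}\le t).$$
So at time $t$ the event has probability at most $\mathbb P(T_{L-\ell}\le t)^d$, which tends to $\Phi(s/\varsigma)^d$.

*Upper bound.* Take $\ell=\lfloor L^{2/3}\rfloor$ and $Q_i=z_i+\{0,\dots,\ell\}^d$. All estimates below are uniform in the initial state.

If $x\in\Lambda_L\setminus\bigcup_iQ_i$, then either its largest coordinate is less than $L-\ell$, or its second largest exceeds $\ell$. By (7.2), $m_A(x)\le\mu(x)\le\rho L-c\ell$. By Theorem 1, all these sites are updated by time $t$ with probability $1-o(1)$.

At time $\sigma(z_i)$, the site $z_i$ has an infected parent. Also $\mu(x-z_i)\le\rho\ell$ for $x\in Q_i$. By the strong Markov property and Theorem 1, all of $Q_i$ is updated by time $\sigma(z_i)+\rho\ell+Cw(\ell)$ with probability $1-o(1)$. Note that $w(\ell)=o(\sqrt L)$.

Put $K=L^{1/4}$ and $t'=t-\rho\ell-Cw(\ell)-2K$. The origin is infected by time $K$ with probability $1-o(1)$. Restart at its first infection time, and apply Proposition 4.1(b) with $a=0$ and $b=z_i$. Conditional independence of the axes gives
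$$\mathbb P_A\big(\max_i\sigma(z_i)\le t'+2K\big)\ge\mathbb P(T_{L-\ell}\le t')^d-o(1).$$
Since $t'=\rho(L-\ell)+(s+o(1))\sqrt L$, the right side tends to $\Phi(s/\varsigma)^d$.

Thus all of $\Lambda_L$ is updated by time $t$ with probability at least $\Phi(s/\varsigma)^d-o(1)$. Lemma 3.1 gives $\mathrm{TV}_A(t)\le1-\Phi(s/\varsigma)^d+o(1)$. ∎
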